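\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{letterthm}{Theorem}
\renewcommand{\theletterthm}{\Alph{letterthm}}
\newtheorem{lettercor}[letterthm]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\F}{\mathcal{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\supp}{supp}

\title{Separability of submodules over Kleinian groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $k$ be a finite field. If $G$ is a convex cocompact Kleinian group of infinite covolume, or a one-relator group with torsion, then every finitely presented $kG$-module is residually finite. If $G$ is the fundamental group of a closed hyperbolic 3-manifold, then every quasiconvex submodule of $kG^n$ is separable.
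\end{abstract}

A system of linear equations over a group algebra $kG$ has infinitely many unknown coefficients, so it can be hard to certify that there is no solution. A natural approach is to pass to a finite quotient of $G$, where the problem becomes one of finite-dimensional linear algebra. Throughout, $k$ is a finite field. The approach then succeeds for every unsolvable system exactly when every finitely presented $kG$-module is \emph{residually finite}, meaning that each non-zero element survives in a finite quotient module. Since 3-manifold groups have a great many finite quotients, they make a good test case.

\begin{question}\label{Main question}
Let $G$ be the fundamental group of a compact hyperbolic 3-manifold with (possibly empty) convex boundary. Is every finitely presented $kG$-module residually finite?
\end{question}

A submodule $N\leq kG^n$ is called \emph{separable} if $kG^n/N$ is residually finite, and we call $G$ \emph{submodule separable} if this holds whenever $N$ is finitely generated. If the permutation module $k[G/H]$ is residually finite then the subgroup $H$ is separable. Thus Question \ref{Main question} asks for a linear strengthening of the subgroup separability of Kleinian groups, which is due to Agol and Wise \cite{agol,wise}.

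Our first theorem answers the question whenever the boundary is non-empty. By a \emph{free-by-cyclic} group we mean a group $F\rtimes\Z$, where $F$ is free of possibly infinite rank. A hyperbolic group is \emph{locally quasiconvex} if all of its finitely generated subgroups are quasiconvex.

\begin{letterthm}\label{introthm: Infinite covolume}
Let $G$ be a locally quasiconvex hyperbolic group which is virtually free-by-cyclic. Then every finitely presented $kG$-module is residually finite.
\end{letterthm}

In particular, the conclusion holds for every convex cocompact Kleinian group of infinite covolume. Such a group is locally quasiconvex by a theorem of Thurston \cite[Proposition 7.1]{morgan} and, if infinite, is virtually free-by-cyclic by work of Kielak--Linton \cite{kl_3manifold,kl_fbc}. One-relator groups with torsion satisfy the hypotheses too, by \cite{kl_fbc} and \cite{linton}.

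Closed hyperbolic 3-manifold groups have distorted subgroups, and hence distorted submodules. The second theorem deals with the undistorted ones.

\begin{letterthm}\label{introthm: Closed}
Let $G$ be the fundamental group of a closed hyperbolic 3-manifold. Then every quasiconvex submodule of $kG^n$ is separable.
\end{letterthm}

Quasiconvex submodules are introduced in Definition \ref{defn: Quasiconvex}. Every quasiconvex subgroup gives rise to one, and if $G$ is compact special (which can be arranged by passing to a finite cover \cite{agol}) then so does every principal left ideal; see Proposition \ref{prop: Principal}.

Theorem \ref{introthm: Infinite covolume} has the following consequences. A \emph{linear subshift of finite type} is a subspace of $(k^n)^G$ cut out by the translates of finitely many linear equations, and a point is \emph{periodic} if its orbit is finite. We write $k[[\wh{G}]]$ for the completed group algebra of the profinite completion.

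\begin{lettercor}\label{introcor}
Let $G$ be as in Theorem \ref{introthm: Infinite covolume}.
\begin{enumerate}[(i)]
\item A finite linear system $xA=b$ has a solution over $kG$ if and only if it has a solution over the group algebra of every finite quotient of $G$. Solvability of such systems is decidable.
\item Periodic points are dense in every linear subshift of finite type over $G$.
\item The ring $k[[\wh{G}]]$ is faithfully flat over $kG$.
\end{enumerate}
\end{lettercor}
\begin{proof}
If there is no solution then $b$ is non-zero in the cokernel of $A$, and so survives in a finite module, on which $G$ acts through a finite quotient. The system is unsolvable over that quotient. Searching simultaneously for a solution and for such a quotient gives the algorithm, which proves (i).

A linear subshift of finite type is the $k$-dual of a finitely presented module $M$. Any finite subspace $V\leq M$ embeds in a finite quotient of $M$, so any functional on $V$ extends to a periodic functional on $M$. This is (ii).

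If $M$ is finitely presented then $k[[\wh{G}]]\otimes_{kG}M$ is its profinite completion $\wh{M}$. A finitely generated left ideal $I$ is finitely presented (Corollary \ref{cor: Coherent}), and its submodules of finite index are finitely generated, hence separable in $kG$. Therefore $\wh{I}\to k[[\wh{G}]]$ is injective, which proves flatness. If $I\neq kG$ then $kG/I$ has a non-zero finite quotient, so $k[[\wh{G}]]I\neq k[[\wh{G}]]$, and (iii) follows.
\end{proof}

The study of residually finite modules goes back to Philip Hall \cite{phall}. For polycyclic groups, whose group rings are Noetherian, it was completed by Jategaonkar and Roseblade \cite{jategaonkar,roseblade}. Rosenmann--Rosset showed that finitely generated one-sided ideals in free group algebras are separable \cite{rosenmann}, in analogy with Marshall Hall's theorem. More recently, completions of modules have been used to detect free factors by Garrido--Jaikin-Zapirain \cite{garrido} and by Jaikin-Zapirain--Souza--Zalesski \cite{jsz}, who treat virtually free groups and graphs of these with virtually cyclic edge groups. We know of no earlier result that answers Question \ref{Main question} for an acylindrical manifold.

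We have not been able to remove the quasiconvexity hypothesis from Theorem \ref{introthm: Closed}, so Question \ref{Main question} remains open for closed manifolds. What is missing is an analogue for modules of the tameness theorem. We do not treat rank-two cusps either. Finite coefficients, on the other hand, are essential: over $\Z$, Theorem \ref{introthm: Infinite covolume} already fails for free groups (Example \ref{eg: Integers}).

Both theorems are proved by letting $G$ act on a tree and cutting a module into vertex and edge pieces. If the vertex pieces are finitely presented, then a ping-pong argument produces finite quotients of them that match along the edges. The main difficulty is that finite presentability is not automatic once the edge groups have non-Noetherian group algebras. We obtain it from a dimension count over the free skew field, which bounds the number of relations that a piece can have modulo an edge group.

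\section{Preliminaries on modules}

Modules are left modules. For a subspace $V$ of a $kG$-module and a subset $Y\subseteq G$, we write $YV=\sum_{y\in Y}yV$. Over a finitely generated group, finite modules are finitely presented, so a submodule of finite index in a finitely generated module is finitely generated.

\begin{lemma}\label{lem: Finite index}
A $kG$-module that is residually finite over a subgroup of finite index is residually finite over $G$. Submodule separability passes to subgroups and to overgroups of finite index.
\end{lemma}
\begin{proof}
A subspace of finite index that is invariant under a subgroup of finite index has finitely many translates, and their intersection is a $kG$-submodule of finite index. This proves the first assertion, and also the claim about overgroups. If $H\leq G$ is any subgroup, then a finitely presented $kH$-module $M$ embeds in the finitely presented $kG$-module $kG\otimes_{kH}M$.
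\end{proof}

\subsection{Trees of modules}

Let $G$ act cocompactly and without inversions on a tree $T$, with base vertex $o$. Vertices and edges will both be called \emph{cells}. The following formalism is essentially Waldhausen's \cite{waldhausen}.

\begin{definition}
A \emph{tree of modules} $\F$ consists of a vector space $\F_c$ for each cell $c$, an injective linear map $\F_e\to\F_v$ whenever $v$ is an endpoint of the edge $e$, and a compatible action of $G$ by linear maps $g:\F_c\to\F_{gc}$.
\end{definition}

Set $C_1(\F)=\bigoplus_e\F_e$ and $C_0(\F)=\bigoplus_v\F_v$. An invariant orientation of $T$ gives a map of $kG$-modules $\partial:C_1(\F)\to C_0(\F)$, whose cokernel we denote by $H_0(\F)$. For example, a $kG$-module $M$ defines a constant tree of modules $\underline{M}$, with $H_0(\underline{M})=M$. For a subtree $S$, let $H_0(\F)_S$ be the span of the images of the spaces $\F_v$ with $v\in S$.

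\begin{lemma}\label{lem: Subtrees}
The map $\partial$ is injective. If $S,S'$ are subtrees that meet, then $H_0(\F)_S\cap H_0(\F)_{S'}=H_0(\F)_{S\cap S'}$.
\end{lemma}
\begin{proof}
If $\partial\xi$ is supported on a subtree then so is $\xi$. Indeed, otherwise $\partial\xi$ would be non-zero at the far end of an edge of $\supp\xi$ at maximal distance from that subtree. Taking the subtree to be a vertex shows that $\partial$ is injective.

Now suppose that $x,x'$ are supported on $S,S'$ and that $x-x'=\partial\xi$. Then $\xi=\eta+\eta'$ with $\eta,\eta'$ supported on $S,S'$, and $x-\partial\eta=x'+\partial\eta'$ is supported on $S\cap S'$.
\end{proof}

Given a $kG$-module $M$, a finite subspace $V\leq M$ and a finite subtree $S$ containing $o$, define $\F^{V,S}\subseteq\underline{M}$ by
\[
\F^{V,S}_c=\sum_{g\,:\,c\in gS}gV~.
\]
The sum runs over finitely many cosets $G_cg$, so this is a finitely generated $kG_c$-module. For $x\in V$, let $[x]\in H_0(\F^{V,S})$ be the class of $x\in\F^{V,S}_o$.

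\begin{lemma}\label{lem: Decomposition}
The classes $[x]$ generate $H_0(\F^{V,S})$. If $\sum_ig_ix_i=0$ in $M$, where $x_i\in V$ and $g_i^{-1}o\in S$, then $\sum_ig_i[x_i]=0$. In particular, if $M$ is finitely presented and generated by $V$, then $H_0(\F^{V,S})=M$ for all sufficiently large $S$.
\end{lemma}
\begin{proof}
Since $gS$ is connected, the element $gx\in\F^{V,S}_v$ has class $g[x]$ for every vertex $v$ of $gS$. This gives the first assertion, and taking $v=o$ gives the second. For the third, apply the second to a finite set of defining relations.
\end{proof}

We say that $G$ induces the \emph{full profinite topology} on a subgroup $H$ if every subgroup of finite index in $H$ contains $H\cap G_0$, for some normal subgroup $G_0$ of finite index in $G$.

\begin{lemma}\label{lem: Finite stalks}
Suppose that $G$ induces the full profinite topology on every vertex stabilizer, and that every $\F_v$ is finite. Then $H_0(\F)$ has a finite quotient into which every $\F_v$ injects.
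\end{lemma}
\begin{proof}
Choose a normal subgroup $G_0$ of finite index such that $G_0\cap G_v$ acts trivially on $\F_v$ for every $v$. Then $\F$ descends to a system of finite vector spaces and injective maps on the finite graph $G_0\backslash T$. Embed all of its vertex spaces in one finite vector space $U$. For each edge, choose an automorphism of $U$ that carries one of the two resulting embeddings of the edge space to the other. This defines a local system on $G_0\backslash T$ with fibre $U$. Its pullback $\mathcal{U}$ is a $G_0$-equivariant tree of modules containing $\F$, in which all the maps are bijective. Hence $H_0(\mathcal{U})\cong U$, and $H_0(\F)\to H_0(\mathcal{U})$ is a $kG_0$-homomorphism which is injective on each $\F_v$. As in Lemma \ref{lem: Finite index}, its kernel contains a $kG$-submodule of finite index.
\end{proof}

\subsection{Modules over hyperbolic groups}

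Now let $G$ be a hyperbolic group, equipped with a word metric in which triangles are $\delta$-slim. We write $(y\cdot z)_p$ for the Gromov product, and regard elements of $kG^n$ as finitely supported functions $G\to k^n$.

\begin{definition}\label{defn: Quasiconvex}
A submodule $N\leq kG^n$ is \emph{quasiconvex} if there is a constant $r$ with the following property. Every $x\in N$ is a sum of elements of $N$, each of which is supported in a ball of radius $r$ centred on a geodesic between two points of $\supp x$.
\end{definition}

Quasiconvex submodules are evidently finitely generated.

\begin{example}
Let $H\leq G$ be quasiconvex and let $N$ be the kernel of $kG\to k[G/H]$. Each $x\in N$ is a linear combination of differences $g-g'$, where $g,g'\in\supp x$ lie in the same coset of $H$. A geodesic from $g$ to $g'$ stays close to that coset, so $g-g'$ is a telescoping sum of differences of nearby elements of $gH$ along the geodesic. Thus $N$ is quasiconvex.
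\end{example}

The ping-pong argument will only use the following weaker property.

\begin{definition}\label{defn: Thin}
A $kG$-module $M$ is \emph{thin} if, for every finite subspace $V\leq M$ and every $\lambda\geq0$, there is a finite subspace $\Omega\leq M$ such that
\[
YV\cap ZV\subseteq\Omega
\]
whenever $Y,Z\subseteq G$ satisfy $(y\cdot z)_1\leq\lambda$ for all $y\in Y$ and $z\in Z$.
\end{definition}

By the stability of quasigeodesics, thinness does not depend on the word metric and is preserved by restriction to a quasiconvex subgroup. It also passes to submodules.

\begin{lemma}\label{lem: Quasiconvex}
Let $N\leq kG^n$ be quasiconvex and let $M=kG^n/N$. Then $M$ is thin. Moreover, for any quasiconvex subgroup $A\leq G$, every finitely generated $kA$-submodule of $M$ embeds in a finitely presented $kA$-module.
\end{lemma}
\begin{proof}
Let $V$ be the image of $k^n$. Every finite subspace lies in $BV$ for some ball $B$, and replacing $Y,Z$ by $YB,ZB$ changes Gromov products by a bounded amount. So it is enough to check Definition \ref{defn: Thin} for this $V$.

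Let $m\in YV\cap ZV$ have lifts $a,b\in kG^n$ supported on $Y,Z$ respectively. Let $Y^*$ be the $(r+\delta)$-neighbourhood of the union of the geodesics from $1$ to points of $Y$, and define $Z^*$ similarly. By quasiconvexity, $a-b=n_Y+n_Z$, where $n_Y,n_Z\in N$ are supported on $Y^*,Z^*$. Then $a-n_Y=b+n_Z$ is a lift of $m$ supported on $Y^*\cap Z^*$. By the triangle inequality, this set lies in the ball of radius $\lambda+2(r+\delta)$ about $1$. Hence $M$ is thin.

A finitely generated $kA$-submodule of $M$ lies in $XV$, for some bounded neighbourhood $X$ of $A$. There is a larger bounded neighbourhood $X'$ that contains the $r$-neighbourhood of every geodesic between points of $X$. The functions supported on $X'$ form a finitely generated free $kA$-module $k[X']^n$. Let $N'$ be the span of those elements of $N\cap k[X']^n$ that are supported in some ball of radius $r$. It is finitely generated over $kA$, and $N\cap k[X]^n\subseteq N'\subseteq N$. Therefore $XV$ embeds in $k[X']^n/N'$.
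\end{proof}

We shall make use of the following fact \cite[Lemma 1.2]{gmrs}.

\begin{lemma}[Gitik--Mitra--Rips--Sageev]\label{lem: GMRS}
If $H$ is a quasiconvex subgroup of a hyperbolic group, then the elements $g$ for which $H\cap gHg^{-1}$ is infinite lie in finitely many double cosets of $H$.
\end{lemma}

\section{Free groups}

The simplest application of trees of modules is to free groups, where it recovers the theorem of Rosenmann--Rosset \cite{rosenmann}. This case serves as the base for everything that follows.

\begin{proposition}\label{prop: Free}
If $W$ is a finitely generated free group, then every finitely presented $kW$-module $M$ is residually finite and thin.
\end{proposition}
\begin{proof}
Let $T$ be the Cayley tree, with $o=1$, and let $V\leq M$ be a finite subspace. By Lemma \ref{lem: Decomposition}, $M=H_0(\F)$ for some $\F\subseteq\underline{M}$ with $V\subseteq\F_o$ and every $\F_c$ finite. By Lemma \ref{lem: Finite stalks}, $V$ embeds in a finite quotient of $M$.

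If $Y,Z$ are as in Definition \ref{defn: Thin}, then the subtrees spanned by $Y\cup\{1\}$ and $Z\cup\{1\}$ intersect within the ball $B$ of radius $\lambda$. Lemma \ref{lem: Subtrees} shows that $YV\cap ZV$ is contained in the finite subspace $H_0(\F)_B$.
\end{proof}

\begin{example}\label{eg: Integers}
Let $W$ be free on $s,t$, let $p$ be a prime, and consider the $\Z W$-module $M$ with one generator $e$ and relations
\[
e=pte~,\qquad p(ps-1)e=0~.
\]
Since $M=pM$, multiplication by $p$ is bijective on every finite quotient, so $(ps-1)e$ dies in every finite quotient. But it is non-zero in $M$. To see this, let $W$ act on $\Q\oplus\Q/\Z$ by $t(x,y)=(x/p,y)$ and $s(x,y)=(x/p,y+x/p^2)$. Then $e=(1,0)$ satisfies the relations, and $(ps-1)e=(0,1/p)$.
\end{example}

\section{Malnormal splittings}

To apply Lemma \ref{lem: Finite stalks} more generally, we need finite quotients of the vertex modules that induce prescribed quotients of the edge modules. The next lemma provides them. It is a linear counterpart of the combination theorems used by Gitik to separate subgroups \cite{gitik_graphs,gitik_pingpong}. A family of subgroups $C_1,\ldots,C_n$ is \emph{malnormal} if $C_i\cap gC_jg^{-1}=1$ unless $i=j$ and $g\in C_i$.

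\begin{lemma}\label{lem: Filling}
Let $C_1,\ldots,C_n$ be a malnormal family of quasiconvex subgroups of a hyperbolic group $A$. Let $M$ be a thin $kA$-module, and let $E_i\leq M$ be finitely generated $kC_i$-submodules. Then there is a finite subspace $\Omega\leq M$ with the following property. If $K_i\leq E_i$ are $kC_i$-submodules with $K_i\cap\Omega=0$, and $K=\sum_iAK_i$, then $K\cap E_j=K_j$ for every $j$.
\end{lemma}
\begin{proof}
Let $\mathcal{Z}$ be the disjoint union of the coset spaces $A/C_i$, and for $Z\in\mathcal{Z}$ let $\pi_Z:A\to Z$ be a nearest-point projection. By standard properties of projections to quasiconvex sets, there is a constant $\kappa$ such that, writing $\pi=\pi_Z$:
\begin{enumerate}[(a)]
\item $d(x,z)\geq d(x,\pi x)+d(\pi x,z)-\kappa$ for all $x\in A$ and $z\in Z$;
\item if $d(\pi x,\pi y)>\kappa$ then $d(x,y)\geq d(x,\pi x)+d(\pi x,\pi y)-\kappa$;
\item $\pi(Z')$ has diameter at most $\kappa$, for every $Z'\neq Z$ in $\mathcal{Z}$.
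\end{enumerate}
Malnormality is used for (c). Choose a finite subspace $V$ with $E_i\subseteq C_iV$ for every $i$, and let $\Omega$ be given by Definition \ref{defn: Thin} with $\lambda=3\kappa$.

For $Z=gC_i$, write $K_Z=gK_i$. Let $e\in K\cap E_j$, and express it as a finite sum $e=\sum_Zx_Z$ with $x_Z\in K_Z$. Let $Z_0$ be the coset $C_j$. We claim that $x_Z=0$ for all $Z\neq Z_0$, which will show that $e\in K_j$.

Suppose not. Among the cosets $Z\neq Z_0$ with $x_Z\neq0$, choose one as far as possible from $1$, and put $\pi=\pi_Z$ and $p=\pi(1)$. Let $Y$ be the union of $Z_0$ and all the cosets $Z'\neq Z$ with $x_{Z'}\neq0$. Each of these cosets contains a point $q$ with $d(1,q)\leq d(1,p)$, and (b) forces $d(p,\pi q)\leq\kappa$. By (c), it follows that $d(p,\pi y)\leq2\kappa$ for all $y\in Y$. By (a), therefore, $(y\cdot z)_p\leq3\kappa$ for all $y\in Y$ and $z\in Z$. Now
\[
x_Z=e-\sum_{Z'\neq Z}x_{Z'}\in YV\cap ZV\subseteq p\,\Omega~.
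\]
If $Z=pC_i$, this says that $p^{-1}x_Z\in K_i\cap\Omega=0$, a contradiction.
\end{proof}

\begin{theorem}\label{thm: Gluing}
Let $G$ act cocompactly and without inversions on a tree $T$, and let $M$ be a finitely presented $kG$-module. Suppose that the following hold at every vertex $v$.
\begin{enumerate}[(i)]
\item The stabilizer $G_v$ is hyperbolic and submodule separable, and $G$ induces the full profinite topology on it.
\item The stabilizers of the edges at $v$ are quasiconvex in $G_v$, and stabilizers of distinct edges at $v$ intersect trivially.
\item Every finitely generated $kG_v$-submodule of $M$ is thin and embeds in a finitely presented $kG_v$-module.
\end{enumerate}
Then $M$ is residually finite.
\end{theorem}
\begin{proof}
Let $0\neq m\in M$. By Lemma \ref{lem: Decomposition}, $M=H_0(\F)$ for some $\F\subseteq\underline{M}$ such that $m\in\F_o$ and each $\F_c$ is finitely generated over $kG_c$. By (i) and (iii), the vertex modules are residually finite, and hence so are the edge modules.

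Let $v$ range over a finite set of orbit representatives of vertices, including $o$, and let $e_1,\ldots,e_n$ represent the $G_v$-orbits of edges at $v$. By (ii), Lemma \ref{lem: Filling} applies to $\F_v$ and its submodules $\F_{e_i}$. When $v=o$, we also include the trivial subgroup in the family, with $E_0=km$ and $K_0=0$. Let $\Omega_v$ be the resulting finite subspace.

Since the edge modules are residually finite, we can equivariantly choose submodules $K_e\leq\F_e$ of finite index that satisfy the finitely many conditions $K_{e_i}\cap\Omega_v=0$. Put $K_v=\sum_iG_vK_{e_i}$. By Lemma \ref{lem: Filling}, the finite spaces $\F_{e_i}/K_{e_i}$ embed in $\F_v/K_v$, and $m\notin K_o$.

The module $K_v$ is finitely generated, so $\F_v/K_v$ embeds in a finitely presented module by (iii), and is residually finite by (i). Choose a finite quotient $\overline{\F}_v$ of it in which the spaces $\F_{e_i}/K_{e_i}$ still embed and in which, if $v=o$, the element $m$ survives. Together with $\overline{\F}_e=\F_e/K_e$, these quotients and their translates form a tree of finite modules $\overline{\F}$, and $M$ maps onto $H_0(\overline{\F})$. By Lemma \ref{lem: Finite stalks}, $m$ survives in a finite quotient.
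\end{proof}

\section{Free-by-cyclic groups}

This section contains the proof of Theorem \ref{introthm: Infinite covolume}. We begin by reducing it to a single kind of splitting.

\begin{definition}
A \emph{malnormal free-factor extension} is an HNN-extension
\[
\Gamma=\langle W,t\mid tPt^{-1}=Q\rangle
\]
in which $W$ is a finitely generated free group, $P$ and $Q$ are free factors of $W$, and $P\cap wQw^{-1}=1$ for all $w\in W$.
\end{definition}

The factors $P$ and $Q$ need not belong to a common free decomposition of $W$. The construction below is a variant of one due to Bieri--Strebel \cite{bieri_strebel}.

\begin{proposition}\label{prop: Embedding}
Every locally quasiconvex, hyperbolic, free-by-cyclic group $G$ has a subgroup of finite index that embeds in a malnormal free-factor extension.
\end{proposition}
\begin{proof}
Write $G=F\rtimes\langle s\rangle$, and take a finite presentation with generators $s$ and $a_1,\ldots,a_r\in F$. Every relator has exponent sum zero in $s$. After conjugating, we may therefore assume that the relators are words in the elements $s^ja_is^{-j}$ with $0\leq j\leq l$. Let $P$ be a finitely generated free factor of $F$ containing these elements, and let $B=\langle P,sPs^{-1}\rangle\leq F$. By the Kurosh theorem, $P$ and $sPs^{-1}$ are free factors of $B$. Define
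\[
\Delta=\langle B,\sigma\mid \sigma p\sigma^{-1}=sps^{-1}\textrm{ for }p\in P\rangle~,
\]
and let $\rho:\Delta\to G$ be the identity on $B$ and send $\sigma$ to $s$. By induction on $j$, the element $\sigma^ja_i\sigma^{-j}$ equals $s^ja_is^{-j}\in P$ for $0\leq j\leq l$. Hence $s\mapsto\sigma$, $a_i\mapsto a_i$ defines a section of $\rho$, and $G$ embeds in $\Delta$.

Let $\Gamma$ be the kernel of the map $\Delta\to\Z/n$ that kills $B$ and sends $\sigma$ to $1$. Write $B_j=\sigma^jB\sigma^{-j}$ and $P_j=\sigma^jP\sigma^{-j}$. Then $\Gamma$ is an HNN-extension of
\[
W=B_0*_{P_1}B_1*_{P_2}\cdots*_{P_{n-1}}B_{n-1}
\]
in which $t=\sigma^n$ conjugates $P=P_0$ to $Q=P_n$. Since $P_j$ and $P_{j+1}$ are both free factors of $B_j$, the group $W$ is free and has $P$ and $Q$ as free factors.

Suppose that $P\cap wQw^{-1}\neq1$ for some $w\in W$. As $\rho$ is injective on $P$, the intersection $P\cap gPg^{-1}$ in $G$ is infinite for $g=\rho(w)s^n\in Fs^n$. But $P\leq F$ is quasiconvex in $G$, so by Lemma \ref{lem: GMRS} such elements $g$ have only finitely many images in $G/F$. Thus $\Gamma$ is as required for all large $n$.
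\end{proof}

Fix a malnormal free-factor extension $\Gamma$. The heart of the paper is the following finiteness theorem.

\begin{theorem}\label{thm: Finiteness}
If $M$ is a finitely presented $k\Gamma$-module, then every finitely generated $kW$-submodule of $M$ is finitely presented.
\end{theorem}

For permutation modules, this says that finitely generated subgroups of $\Gamma$ meet $W$ in finitely generated subgroups, which is a case of Linton's local quasiconvexity theorem \cite{linton}. We count relations by means of $\Tor$ with coefficients in a division ring, as in \cite{jaikin_hn,jaikin_linton}.

The normal closure $F$ of $W$ in $\Gamma$ is an amalgam of the groups $t^iWt^{-i}$ along free factors, so is free. We use two facts about group algebras of free groups \cite{cohn,lewin}. First, submodules of free modules are free. Second, $kF$ embeds in a universal division ring of fractions $D$, to which every automorphism of $kF$ extends. For $H\leq F$ and a $kH$-module $X$, consider the $D$-vector space
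\[
\Phi_H(X)=\Tor_1^{kH}(D,X)~.
\]
If $X=kW^n/N$, then $N$ is free and $0\to\Phi_W(X)\to D\otimes_{kW}N\to D^n$ is exact. So a finitely generated $kW$-module $X$ is finitely presented if and only if $\dim\Phi_W(X)<\infty$.

Since $P$ is a free factor, $W$ acts on a tree $T_P$ with one orbit of vertices, vertex stabilizer $W_o=P$, and finitely many free orbits of edges. For a tree of modules $\F$ on $T_P$, let
\[
d_\F:D\otimes_{kW}C_1(\F)\to D\otimes_{kW}C_0(\F)
\]
be induced by $\partial$. The module $C_1(\F)$ is free and $C_0(\F)$ is induced from $\F_o$, so there is an exact sequence
\begin{equation}\label{eqn: Relative}
0\to\Phi_P(\F_o)\to\Phi_W(H_0(\F))\to\ker d_\F\to0~.
\end{equation}
In particular, $\Phi_P(X)$ is a subspace of $\Phi_W(X)$ for every $kW$-module $X$. The domain of $d_\F$ is the sum of the spaces $D\otimes_k\F_e$ over orbit representatives $e$, and so
\begin{equation}\label{eqn: Monotone}
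\F\subseteq\F'\quad\Longrightarrow\quad\ker d_\F\subseteq\ker d_{\F'}~.
\end{equation}
The same remarks apply with $Q$ in place of $P$.

In the next three lemmas, $M$ is a finitely presented $k\Gamma$-module with $a$ defining relations, and $X\leq M$ is a finitely generated $kW$-submodule.

\begin{lemma}\label{lem: Codimension}
Both $\Phi_P(M)$ and $\Phi_Q(M)$ have codimension at most $a$ in $\Phi_W(M)$.
\end{lemma}
\begin{proof}
Conjugation by $t$ extends to $D$, so $k\Gamma$ lies in the skew Laurent polynomial ring $R=\bigoplus_{i\in\Z}t^iD$, which is an Ore domain. The $R$-module $\Tor_1^{k\Gamma}(R,M)$ is a subquotient of $R^a$, and so contains no free submodule of rank greater than $a$.

The Bass--Serre tree of $\Gamma$ gives an exact sequence
\[
0\to k\Gamma\otimes_{kP}M\to k\Gamma\otimes_{kW}M\to M\to0~,
\]
in which the first map sends $g\otimes m$ to $g\otimes m-gt^{-1}\otimes tm$. Applying $\Tor_1^{k\Gamma}(R,-)$ and Shapiro's lemma, we get an exact sequence of $R$-modules
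\[
\bigoplus_it^i\Phi_P(M)\stackrel{\theta}{\longrightarrow}\bigoplus_it^i\Phi_W(M)\to\Tor_1^{k\Gamma}(R,M)~.
\]
Here $\theta(t^iy)=t^iy-t^{i-1}\beta(y)$, where $\beta:\Phi_P(M)\to\Phi_Q(M)$ is the additive bijection induced by conjugation by $t$. Thus a non-zero element of the image of $\theta$ has its highest coefficient in $\Phi_P(M)$ and its lowest coefficient in $\Phi_Q(M)$.

Let $L$ be a complement in $\Phi_W(M)$ to either of these two subspaces. Then the free $R$-module $\bigoplus_it^iL$ meets the image of $\theta$ trivially, and so embeds in $\Tor_1^{k\Gamma}(R,M)$. Hence $\dim L\leq a$.
\end{proof}

We deduce that $X$ is finitely presented relative to $P$. The idea of minimizing an Euler characteristic is borrowed from Feighn--Handel \cite{feighn_handel}.

\begin{lemma}\label{lem: Relative presentation}
There is a tree of modules $\F$ on $T_P$, with finite edge spaces, such that $H_0(\F)\cong X$.
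\end{lemma}
\begin{proof}
Let $V$ be a finite subspace generating $X$. Call a tree of modules $\F\subseteq\underline{X}$ \emph{admissible} if each $\F_c$ is finitely generated over $kW_c$, the space $\F_o$ contains $V$, and the image of $V$ generates $H_0(\F)$. For instance, $\F^{V,\{o\}}$ is admissible. For admissible $\F$, the edge spaces are finite, $H_0(\F)\to X$ is surjective, and
\[
\chi(\F)=\dim D\otimes_{kW}C_0(\F)-\dim D\otimes_{kW}C_1(\F)
\]
is an integer. By (\ref{eqn: Relative}), (\ref{eqn: Monotone}) and Lemma \ref{lem: Codimension},
\[
\chi(\F)\geq-\dim\ker d_\F\geq-\dim\ker d_{\underline{M}}\geq-a~.
\]
Choose an admissible $\F$ that minimizes $\chi$, and suppose that $x\neq0$ lies in the kernel of $H_0(\F)\to X$.

Write $x$ as a sum of translates of elements of $V$. By Lemma \ref{lem: Decomposition}, if $S$ is a large enough finite subtree then $\F'=\F+\F^{V,S}$ is admissible, and $H_0(\F)\to H_0(\F')$ is a surjection that kills $x$. Set $\overline{C}_i=C_i(\F')/C_i(\F)$. Since $\partial$ is injective, the snake lemma shows that $\overline{C}_1\to\overline{C}_0$ is surjective and has non-zero kernel. The module $\overline{C}_1$ is free, of finite rank $n$ say. Because $kW$ embeds in $D$, it follows that $\dim D\otimes_{kW}\overline{C}_0\leq n-1$. Therefore
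\[
\chi(\F')\leq\chi(\F)+(n-1)-n<\chi(\F)~,
\]
contrary to the choice of $\F$.
\end{proof}

So far we have not used the assumption that conjugates of $P$ and $Q$ intersect trivially. It enters in the next step.

\begin{lemma}\label{lem: Transverse}
The space $\Phi_Q(X)$ is finite-dimensional.
\end{lemma}
\begin{proof}
Let $\F$ be as in Lemma \ref{lem: Relative presentation}. The group $Q$ acts freely on $T_P$, so $C_1(\F)\to C_0(\F)$ is a free resolution of $X$ over $kQ$, and $\Phi_Q(X)$ is the kernel of
\[
D\otimes_{kQ}C_1(\F)\to D\otimes_{kQ}C_0(\F)~.
\]
This is the chain complex of a system of vector spaces $D\otimes_k\F_c$ on the graph $Q\backslash T_P$. Its edge spaces are finite-dimensional and inject into the adjacent vertex spaces. By injectivity, the support of a cycle is a finite subgraph with no vertex of valence one, so it lies in the core of $Q\backslash T_P$. The core is finite, since $Q$ is finitely generated.
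\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: Finiteness}]
Applying (\ref{eqn: Relative}) and (\ref{eqn: Monotone}) to $\underline{X}\subseteq\underline{M}$ on the tree $T_Q$, we see that $\Phi_W(X)/\Phi_Q(X)$ embeds in $\Phi_W(M)/\Phi_Q(M)$. By Lemmas \ref{lem: Codimension} and \ref{lem: Transverse}, $\Phi_W(X)$ is finite-dimensional, so $X$ is finitely presented.
\end{proof}

The pieces can now be put together.

\begin{proof}[Proof of Theorem \ref{introthm: Infinite covolume}]
By Lemma \ref{lem: Finite index} and Proposition \ref{prop: Embedding}, it suffices to consider a finitely presented module $M$ over a malnormal free-factor extension $\Gamma$. We check the hypotheses of Theorem \ref{thm: Gluing} for the Bass--Serre tree. Free factors are quasiconvex and malnormal, so (ii) holds. Theorem \ref{thm: Finiteness} and Proposition \ref{prop: Free} give (iii), and the latter also shows that $W$ is submodule separable.

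It remains to see that $\Gamma$ induces the full profinite topology on $W$. Fix a finite quotient $\overline{W}$ of $W$. For a finitely generated group $H$, let $H^\circ$ be the intersection of the kernels of all homomorphisms $H\to\overline{W}$; it has finite index. Since $P$ and $Q$ are retracts of $W$, we have $W^\circ\cap P=P^\circ$ and $W^\circ\cap Q=Q^\circ=tP^\circ t^{-1}$. Hence $\Gamma$ maps onto an HNN-extension of the finite group $W/W^\circ$. This extension is virtually free, so it has a finite quotient in which $W/W^\circ$ embeds.
\end{proof}

The proof of Corollary \ref{introcor} used the coherence of $kG$. Results of this kind for free-by-cyclic groups are due to Jaikin-Zapirain--Linton \cite{jaikin_linton}; the case we need can be read off from the above.

\begin{corollary}\label{cor: Coherent}
If $G$ is as in Theorem \ref{introthm: Infinite covolume}, then every finitely presented $kG$-module is of type $FP_\infty$. In particular, finitely generated left ideals of $kG$ are finitely presented.
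\end{corollary}
\begin{proof}
The property passes to overgroups of finite index by restriction, and to subgroups because induction is faithfully exact. So we may take $G=\Gamma$. By Lemmas \ref{lem: Subtrees} and \ref{lem: Decomposition}, a finitely presented module $M$ fits into an exact sequence
\[
0\to k\Gamma\otimes_{kP}E\to k\Gamma\otimes_{kW}X\to M\to0~,
\]
where $E\leq X\leq M$ are finitely generated over $kP$ and $kW$ respectively. The functor $\Phi_P$ is left exact, so $\Phi_P(E)\leq\Phi_P(X)\leq\Phi_W(X)$. By Theorem \ref{thm: Finiteness}, $X$ and $E$ are thus finitely presented modules over free groups, and so are of type $FP_\infty$.
\end{proof}

\section{Closed hyperbolic 3-manifolds}

We now cut a closed manifold along a surface, and apply Theorem \ref{introthm: Infinite covolume} to the pieces.

\begin{proof}[Proof of Theorem \ref{introthm: Closed}]
Let $N\leq kG^n$ be quasiconvex, and let $M=kG^n/N$. By Kahn--Markovic \cite{kahn_markovic}, $G$ has a quasiconvex subgroup $C$ isomorphic to the fundamental group of a closed orientable surface, which we may assume preserves the orientation of $\mathbb{H}^3$. By Agol's theorem \cite{agol}, every finitely generated subgroup of $G$ is separable. So, by Scott's criterion \cite{scott}, the surface lifts to an embedding in an orientable finite cover, with fundamental group $G_0\geq C$. Shrinking $G_0$, we may also assume that it avoids the finitely many double cosets $CgC\neq C$ of Lemma \ref{lem: GMRS}. Then $C$ is malnormal in $G_0$.

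Let $G_0$ act on the tree dual to the surface. Distinct edges have trivially intersecting stabilizers. The edge stabilizers are quasiconvex, and therefore so are the vertex stabilizers \cite[Proposition 1.2]{bowditch}. The latter are fundamental groups of aspherical 3-manifolds with non-empty boundary, so they have infinite index. They are therefore convex cocompact Kleinian groups of infinite covolume, and are submodule separable by Theorem \ref{introthm: Infinite covolume}. Their subgroups of finite index are separable in $G_0$, so $G_0$ induces the full profinite topology on them. This verifies hypotheses (i) and (ii) of Theorem \ref{thm: Gluing}, and (iii) is Lemma \ref{lem: Quasiconvex}. Hence $M$ is residually finite over $G_0$, and so over $G$ by Lemma \ref{lem: Finite index}.
\end{proof}

To finish, we exhibit a large supply of quasiconvex submodules that do not come from subgroups. A group is \emph{compact special} if it is the fundamental group of a compact special cube complex \cite{haglund_wise}.

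\begin{proposition}\label{prop: Principal}
If $G$ is hyperbolic and compact special, then every principal left ideal $kGa$ is quasiconvex.
\end{proposition}
\begin{proof}
We may assume that $a\neq0$. The group $G$ embeds in a right-angled Artin group \cite{haglund_wise}, so it is bi-orderable \cite{duchamp}, and $kG$ lies in the Malcev--Neumann division ring $k((G))$ of series with well-ordered support. Identify $G$ with an orbit of vertices in the universal cover $\mathcal{X}$ of the cube complex.

We claim that there is a constant $r$ such that, for every half-space $\mathfrak{h}$ and every $x\in kG$,
\[
\supp(xa)\subseteq\mathfrak{h}\quad\Longrightarrow\quad d(g,\mathfrak{h})\leq r\textrm{ for all }g\in\supp x~.
\]
There are finitely many orbits of half-spaces, so we may fix $\mathfrak{h}$. Let $C$ be its stabilizer, let $H=G\cap\mathfrak{h}$, and let $\Sigma=\supp a\cup\{1\}$. Right multiplication by $a$ is an injective $k((C))$-linear endomorphism of
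\[
\mathcal{E}=\bigoplus_{Cg\in C\backslash G}k((C))g\subseteq k((G))~.
\]
Let $L\leq\mathcal{E}$ consist of those $y$ such that $y$ is supported on $G\smallsetminus H$ and $ya$ is supported on $H\Sigma$. For such $y$, the support of $ya$ lies in $H\Sigma\cap(G\smallsetminus H)\Sigma$. This set is within bounded distance of the bounding hyperplane, so it is a finite union of cosets $Cg$. Hence $L$ is finite-dimensional over $k((C))$. All of its elements are therefore supported on one finite union of cosets, which lies in a bounded neighbourhood of $\mathfrak{h}$. If $\supp(xa)\subseteq\mathfrak{h}$, then the restriction of $x$ to $G\smallsetminus H$ belongs to $L$, and the claim follows.

Let $Y$ be the cubical convex hull of $\supp(xa)$. A vertex at distance greater than $r\dim\mathcal{X}$ from $Y$ is separated from $Y$ by more than $r$ pairwise disjoint hyperplanes. By the claim, it does not lie in $\supp x$. The union of the geodesics between points of $\supp(xa)$ is uniformly quasiconvex, so $Y$ lies in a uniformly bounded neighbourhood of it \cite[Theorem H]{haglund}. Writing $x=\sum_gx_gg$, we conclude that $xa=\sum_gx_g\,ga$ is a decomposition of the kind required by Definition \ref{defn: Quasiconvex}.
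\end{proof}

Combining this with Theorem \ref{introthm: Closed} gives a local-to-global principle for divisibility.

\begin{corollary}
Let $G$ be the fundamental group of a closed hyperbolic 3-manifold, and suppose that $G$ is compact special. If $a,b\in kG$, and $b$ is a left multiple of $a$ in the group algebra of every finite quotient of $G$, then $b$ is a left multiple of $a$ in $kG$.
\end{corollary}

\end{document}
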